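\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\ff{{\mathcal F}}
\def\G{{\mathcal G}}
\def\rr{{\mathcal R}}
\def\jj{{\mathcal J}}
\def\tM{\widetilde{M}}
\def\tPsi{\widetilde{\Psi}}
\def\dist{\mathop{\rm dist}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Sym{\mathop{\rm Sym}\nolimits}
\def\ep{\epsilon}
\def\bs{\bigskip}
\def\ms{\medskip}
\def\endofproof{\hfill\rule{6pt}{6pt}}

\begin{document}

\begin{center}
{\large\bf Rigidity of horospherical foliations\\ in variable negative curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\footnotesize
\noindent
{\bf Abstract.} We prove a version of Ratner's rigidity theorem for closed manifolds of variable negative curvature
in every dimension $n\geq 3$: if the horospherical foliations of two such manifolds are measurably isomorphic by a
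leafwise isometry, then their geodesic flows are topologically conjugate up to a constant rescaling of time.
No pinching is assumed. Unless the manifolds are locally symmetric, a single pair of isometric horospheres already
gives such a conjugacy between finite covers.\par}

\section{Introduction and Results}

\subsection{Introduction}

Ratner \cite{R} discovered that a hyperbolic surface of finite area can be recovered from its horocycle flow,
regarded merely as a measure preserving system. In higher dimensions the horocycle flow is replaced by the
horospherical foliation of the unit tangent bundle, and its time parameter by the Riemannian metric on the
horospheres. In this form Ratner's theorem was extended by Flaminio \cite{Fl} to manifolds of constant negative
curvature and by Witte \cite{W} to locally symmetric spaces. See also \cite{FS} for geometrically finite
hyperbolic manifolds. All these works use an action of a unipotent group on a homogeneous space.

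In variable curvature there is no such action. For closed surfaces, Feldman and Ornstein \cite{FO} nevertheless
showed that a measurable isomorphism between uniformly parametrized horocycle flows leads to a topological
conjugacy between the geodesic flows. To our knowledge, no corresponding result has been available in higher
dimensions. The existing theorems there begin with more information. One line of work, going from Marcus \cite{M}
and Abe \cite{A} for surfaces to Burniol Clotet \cite{Bu} for three-dimensional Anosov flows and Gogolev \cite{G}
for several classes of flows in higher dimensions, begins with a {\it homeomorphism} between the foliations.
Furman \cite{Fu} treats measurable maps between spaces of horospheres which are {\it equivariant} under a given
isomorphism of the fundamental groups.

A related question was raised by Besson, Courtois and Hersonsky (Question 0.1 in \cite{BCH1}): is the geometry of
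a closed negatively curved manifold of dimension at least three determined by that of its horospheres? They
proved that a flat horosphere forces the curvature to be constant (\cite{BCH1}, \cite{BCH2}).

Here we establish measurable rigidity of horospherical foliations for all closed negatively curved manifolds of
dimension at least three. We deduce it from a stronger fact: outside the locally symmetric case, the intrinsic
metric of {\it one} horosphere determines the geodesic flow, up to finite covers and the unit of time.
As in \cite{FO}, the conclusion is a conjugacy of flows. We do not prove that the manifolds are homothetic.
Thus the question of \cite{BCH1} is not answered in full, but it is reduced to the marked length spectrum
conjecture of Burns and Katok \cite{BK}.

The proof has two parts. (a) Two nearby horospheres drift apart first in the direction of the geodesic flow, by an
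amount given by the temporal distance function. If they are isometric, this produces an expanding map of a
horosphere which almost preserves each orbit of its isometry group, and then the horosphere must be homogeneous.
The principle of extracting an extra symmetry from the drift of nearby orbits is Ratner's. (b) If the horospheres
are homogeneous, their second fundamental form satisfies algebraic equations with smooth coefficients. By studying
the focal points of the other solutions we show that it is a smooth function on the unit tangent bundle. Then the
theorems of Benoist, Foulon and Labourie \cite{BFL} and Besson, Courtois and Gallot \cite{BCG} apply.

Sect. 1.2 gives the precise statements, and Sect. 2 collects standard facts about geodesic flows. In Sect. 3 we
formulate the Main Lemma 3.2, a discreteness property of isometries between horospheres, and use it to construct a
common finite cover. Theorems 1.1 and 1.2 and Corollary 1.4 are derived in Sect. 4. The Main Lemma, which is part
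(a) above, is proved in Sect. 5. Theorem 1.3, which is part (b), is proved in Sect. 6.

\subsection{Statement of results}

Throughout, $M$, $M_1$ and $M_2$ are closed connected $C^\infty$ Riemannian manifolds of negative sectional
curvature and dimension $n\geq 3$. We write $\phi_t$ for the geodesic flow on each of the unit tangent bundles.
The {\it horospherical foliation} of $SM$ is the strong unstable foliation of $\phi_t$. Each leaf is given the
metric pulled back from $M$, which makes it isometric to a horosphere in the universal cover $\tM$.

By a theorem of Bowen and Marcus \cite{BM}, there is a unique probability measure $\mu$ on $SM$ which is locally
the product of the Riemannian volume on leaves and a holonomy invariant transverse measure.
A {\it measurable isomorphism} between the horospherical foliations of $SM_1$ and $SM_2$ is a measure preserving
Borel bijection $\Phi$ between Borel sets of full measure, both of them unions of leaves, which maps each leaf
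isometrically onto a leaf. We say that the geodesic flows are {\it conjugate up to scale} if there are a constant
$c>0$ and a homeomorphism $\Theta : SM_1 \longrightarrow SM_2$ with $\Theta\circ\phi_t = \phi_{ct}\circ\Theta$
for all $t\in\R$.

\bs
\noindent
{\bf Theorem 1.1.} {\it Let $\Phi$ be a measurable isomorphism between the horospherical foliations of $SM_1$ and
$SM_2$. Then the geodesic flows of $M_1$ and $M_2$ are conjugate up to scale. In particular, the fundamental groups
are isomorphic and the marked length spectra are proportional. Moreover, if $M_1$ is not locally symmetric,
then $\Phi$ agrees almost everywhere with a homeomorphism.}

\bs

When both manifolds are locally symmetric this is the theorem of Flaminio and Witte. The remaining cases come
from the next result, in which no measure appears.

\bs
\noindent
{\bf Theorem 1.2.} {\it Assume that some horosphere of $\tM_1$ is isometric to some horosphere of $\tM_2$.
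Then one of the following holds.}

\ms
(a) {\it $\tM_1$ and $\tM_2$ are homothetic symmetric spaces.}

\ms
(b) {\it There are finite covers $M'_1$ of $M_1$ and $M'_2$ of $M_2$ whose geodesic flows are conjugate up to scale.
The given isometry is induced by a homeomorphism $SM'_1\longrightarrow SM'_2$ which maps every leaf isometrically
onto a leaf.}

\bs

Nothing of this kind is true for $n=2$, where all horocycles are isometric. The conjecture in \cite{BK} would imply
that $M'_1$ and $M'_2$ in (b) are homothetic.

The two cases are distinguished by the following extension of the flat horosphere theorem.

\bs
\noindent
{\bf Theorem 1.3.} {\it Assume that on some horosphere of $\tM$ the scalar curvature and the norm of the curvature
tensor of the induced metric are constant, as is the case if this horosphere is homogeneous. Then $M$ is locally
symmetric.}

\bs

Horospheres of symmetric spaces have transitive isometry groups. In every other case there are very few isometries.

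\bs
\noindent
{\bf Corollary 1.4.} {\it If $M$ is not locally symmetric, there is an integer $N$ such that each leaf of the
horospherical foliation admits exactly $N$ isometries onto leaves of this foliation. In particular, the isometry
group of every horosphere has at most $N$ elements.}

\section{Preliminaries}

Set $m=n-1$. For $v\in S\tM$ let $v^{\pm}\in\partial\tM$ be the endpoints of the geodesic determined by $v$.
We denote by $W^u(v)$ and $W^s(v)$ the strong unstable and stable leaves through $v$, in $SM$ or in $S\tM$, and
by $d^u$ and $d^s$ the distances along them. The word {\it leaf} alone means a strong unstable leaf.
By $\dist$ we denote the distance of an auxiliary Riemannian metric on $SM$ or on a compact bundle over $SM$.
The following facts are standard (see \cite{E}, \cite{HI}, \cite{HPS}).

\ms
(P1) The leaves are complete, are diffeomorphic to $\R^m$, and locally depend continuously on the base point in the
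$C^\infty$ topology. So their injectivity radii are bounded below. Leaves of $S\tM$ project isometrically onto
leaves of $SM$. The same is true for stable leaves.

(P2) There are $0<a\leq b$ such that for $t\geq 0$ the map $\phi_t$ multiplies lengths in unstable leaves by a factor
in $[e^{at},e^{bt}]$, and lengths in stable leaves by a factor in $[e^{-bt},e^{-at}]$. So the leaves have
polynomial volume growth.

(P3) Every leaf is dense in $SM$, and the map $\phi_1$ is topologically mixing.

(P4) Two vectors in a stable or unstable leaf of $S\tM$ whose footpoints are at distance $r$ in $\tM$ are at distance
at most $\frac{2}{b}\sinh\frac{br}{2}$ in the leaf. If a sequence leaves every compact subset of $W^u(v)$, then its
footpoints converge to $v^-$.

\ms

Let $x,y\in S\tM$ and $x^+\neq y^-$. Denote by $[x,y]$ the vector in $W^u(y)$ with forward endpoint $x^+$.
The {\it temporal distance} $\Delta(x,y)$ and the number $\varrho(x,y)$ are defined by
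$$[x,y]\in W^s(\phi_{\Delta(x,y)}x) \quad , \quad \varrho(x,y) = d^s(\phi_{\Delta(x,y)}x,[x,y]) .$$
The maps $[\cdot,\cdot]$ and $\Delta$ are continuous, $\varrho$ is locally bounded, and all three are compatible
with deck transformations. For $t\geq 0$ we have
\begin{equation}\label{eq:temp}
\Delta(\phi_tx,\phi_ty) = \Delta(x,y) \quad , \quad \varrho(\phi_tx,\phi_ty)\leq e^{-at}\varrho(x,y) .
\end{equation}

Let $K(v)=R(\cdot,v)v$ be the Jacobi operator on $v^\perp$; it is negative definite. Let $U(v)$ be the shape operator
of the unstable horosphere through $v$, and set $S(v)=U(-v)$. These are positive definite operators on $v^\perp$,
continuous in $v$, and their covariant derivatives along the flow satisfy
\begin{equation}\label{eq:ric}
U' = -U^2-K \quad , \quad S' = S^2+K .
\end{equation}
The unstable space $E^u(v)$ is the graph of $U(v)$. All derivatives of $U$ along weak unstable leaves exist and are
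continuous, and so are those of $S$ along weak stable leaves. If $R^\top(v)$ is the compression of the curvature
operator of $M$ to $\Lambda^2v^\perp$, then by the Gauss equation the curvature operator of $W^u(v)$ at $v$ is
\begin{equation}\label{eq:gauss}
R^\top(v)+\Lambda^2U(v) .
\end{equation}

\section{Isometries between horospheres}

\subsection{Frames and the Main Lemma}

Let $\ff\longrightarrow SM$ be the principal $O(m)$-bundle of orthonormal frames tangent to the leaves. It is
compact. Its restriction $\ff(W)$ to a leaf $W$ is the frame bundle of $W$. We give $\ff(W)$ its natural complete
metric, for which the projection to $W$ is a Riemannian submersion and isometries between leaves act isometrically.
The distance in $\ff(W)$ is again denoted by $d^u$; it is infinite between the two components.
A function on $\ff$ is {\it leafwise smooth} if all its derivatives along the manifolds $\ff(W)$, including the
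function itself, exist and are continuous on $\ff$.

The group $\R$ acts on $\ff$ by moving a frame parallel to itself along the geodesic {\it of its leaf} determined by
its first vector. Together with the action of $O(m)$ this defines an action of the free product $\G=O(m)*\R$ by
homeomorphisms, which by (P1) preserves the class of leafwise smooth functions. The orbits are the sets $\ff(W)$.
Hence, by (P3),
\begin{equation}\label{eq:min}
\mbox{\it every non-empty closed $\G$-invariant subset of $\ff$ equals $\ff$.}
\end{equation}

Let $\rr(\alpha)\in\R^{m^4}$ be the list of components, in the frame $\alpha$, of the curvature tensor of its leaf.
The map $\rr$ is leafwise smooth. For two frames $\alpha,\beta$, possibly over different manifolds,
write $\alpha\approx\beta$ if some isometry between their leaves takes $\alpha$ to $\beta$. Such an isometry is unique.
As the leaves are complete and simply connected, the Cartan--Ambrose--Hicks theorem (see \cite{CE}) says that
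\begin{equation}\label{eq:cah}
\alpha\approx\beta \quad\Longleftrightarrow\quad \rr(\alpha g)=\rr(\beta g)\ \mbox{ for all } g\in\G .
\end{equation}

\ms
\noindent
{\bf Lemma 3.1.} {\it The relation $\approx$ is closed and $\G$-invariant. If one leaf in $SM$ is homogeneous,
then all are.}

\bs
\noindent
{\it Proof.} The first assertion follows from (\ref{eq:cah}). Let $W$ be homogeneous and $\alpha\in\ff(W)$. The set of
$v\in SM$ over which there is a frame $\beta\approx\alpha$ is closed and contains $W$. So it equals $SM$, and all leaves
are isometric to $W$.
\endofproof

\bs
\noindent
{\bf Main Lemma 3.2.} {\it Assume that the leaves in $SM$ are not homogeneous. Then there exists $\ep_0>0$ such that
$\dist(\alpha,\beta)\geq\ep_0$ for any two different frames $\alpha,\beta\in\ff$ with $\alpha\approx\beta$.}

\bs

The proof is postponed until Sect. 5.

\subsection{A common finite cover}

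Let $\ff_1$ and $\ff_2$ be the frame bundles corresponding to $M_1$ and $M_2$. Set
$$\jj=\{(\alpha,\beta)\in\ff_1\times\ff_2 : \alpha\approx\beta\} \quad , \quad J=\jj/O(m) .$$
Thus $J$ is the compact space of all triples $(v,w,\iota)$, where $v\in SM_1$, $w\in SM_2$ and
$\iota : W^u(v)\longrightarrow W^u(w)$ is an isometry with $\iota(v)=w$.

\bs
\noindent
{\bf Lemma 3.3.} {\it Assume that a non-homogeneous leaf in $SM_1$ is isometric to a leaf in $SM_2$. Then both
projections $J\longrightarrow SM_i$ are finite coverings. Each component of $J$ is thereby identified with $SM'_1$
and with $SM'_2$ for some finite covers $M'_i$ of $M_i$, and the resulting homeomorphism
$\Psi : SM'_1\longrightarrow SM'_2$ maps every leaf isometrically onto a leaf.}

\bs
\noindent
{\it Proof.} By Lemma 3.1 the Main Lemma applies to both manifolds, say with the same $\ep_0$.
So the fibre of $\jj$ over $\alpha\in\ff_1$ is an $\ep_0$-separated subset of $\ff_2$. Its cardinality $N(\alpha)$ is
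therefore bounded and, since $\jj$ is closed, upper semicontinuous. It is also $\G$-invariant and not identically
zero. By (\ref{eq:min}), applied to the set where it is maximal, $N(\alpha)$ is a constant $N\geq 1$.

Let $\beta_1,\ldots,\beta_N$ be the fibre over $\alpha$. For $\alpha'$ near $\alpha$, the fibre over $\alpha'$ lies in
the union of the balls of radius $\ep_0/3$ about the $\beta_j$. It has at most one point in each ball, and hence
exactly one. This point depends continuously on $\alpha'$ because $\jj$ is closed. So $\jj\longrightarrow\ff_1$ is a
covering. Using local sections of $\ff_1$ we see that $J\longrightarrow SM_1$ is a covering as well.
The same argument applies to $M_2$.

Since $n\geq 3$, we have $\pi_1(SM_i)=\pi_1(M_i)$, so every connected finite cover of $SM_i$ has the form $SM'_i$.
For an isometry $\iota : W_1\longrightarrow W_2$ between leaves, the set $\{(v,\iota(v),\iota) : v\in W_1\}$ is a
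lift to $J$ of both $W_1$ and $W_2$. These sets cover $J$, which proves the last assertion.
\endofproof

\section{Proofs of the Main Results}

In this section we assume the Main Lemma and Theorem 1.3. The next lemma belongs to the topological theory
developed in \cite{M}, \cite{A}, \cite{Bu} and \cite{G}. For geodesic flows the argument is short, and we
include it.

\bs
\noindent
{\bf Lemma 4.1.} {\it If a homeomorphism $\Psi : SM_1\longrightarrow SM_2$ maps every leaf isometrically onto a leaf,
then the geodesic flows are conjugate up to scale.}

\bs
\noindent
{\it Proof.} Lift $\Psi$ to $\tPsi : S\tM_1\longrightarrow S\tM_2$. The lift is equivariant under an isomorphism
$\rho : \pi_1(M_1)\longrightarrow\pi_1(M_2)$. So it is a quasi-isometry and induces an equivariant homeomorphism
$\psi : \partial\tM_1\longrightarrow\partial\tM_2$. By (P4), $(\tPsi v)^-=\psi(v^-)$ for all $v$. Therefore
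$$\tPsi(\phi_tv)\in W^u(\phi_{\tau(v,t)}\tPsi v)$$
for a unique $\tau(v,t)\in\R$. The function $\tau$ is continuous, invariant under deck transformations, and constant
along leaves. By (P3) it does not depend on $v$. It is then additive in $t$, so $\tau(v,t)=ct$ for a constant $c$.

Let $\gamma\neq 1$ in $\pi_1(M_1)$ have translation length $\ell_1$, and choose $v$ with $\gamma v=\phi_{\ell_1}v$.
Then $\psi(v^-)$ is the repelling fixed point of $\rho(\gamma)$. So $\rho(\gamma)$ maps $W^u(\tPsi v)$ onto
$\phi_{\ell_2}W^u(\tPsi v)$, where $\ell_2$ is its translation length. Thus $\ell_2=c\,\ell_1$, and $c>0$.

Set $\Theta_t=\phi_{-ct}\circ\Psi\circ\phi_t$. Then $\Theta_tv\in W^u(\Psi v)$, and by (P4) and compactness there
is $C$ with $d^u(\Theta_sv,\Psi v)\leq C$ for all $v$ and $s\in[0,1]$. Now (P2) gives
$$d^u(\Theta_{t+s}v,\Theta_tv)\leq Ce^{-act} \quad , \quad t\geq 0\ ,\ s\in[0,1] .$$
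Hence $\Theta_t$ converges uniformly, as $t\to\infty$, to a continuous map $\Theta$ at bounded $d^u$-distance from
$\Psi$, and $\Theta\circ\phi_t=\phi_{ct}\circ\Theta$. Construct $\Theta'$ from $\Psi^{-1}$ in the same way.
Each of $\Theta'\circ\Theta$ and $\Theta\circ\Theta'$ commutes with the flow and moves points a bounded distance along
their leaves. By (P2) both are the identity.
\endofproof

\bs
\noindent
{\it Proof of Theorem} 1.2. If the two horospheres are homogeneous, then $\tM_1$ and $\tM_2$ are symmetric by
Theorem 1.3. The horospheres of a real, complex, quaternionic or octonionic hyperbolic space of real dimension $n$
have volume growth of degree $n-1$, $n$, $n+2$ or $n+6$, respectively. So the two spaces are homothetic, and (a) holds.
Otherwise apply Lemma 3.3 to the component of $J$ containing the given isometry, and then apply Lemma 4.1 to $M'_1$
and $M'_2$. This gives (b).
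\endofproof

\bs
\noindent
{\it Proof of Theorem} 1.1. The map $\Phi$ provides a pair of isometric leaves. If they are homogeneous, both
manifolds are locally symmetric by Theorem 1.3. Closed locally symmetric manifolds of negative curvature with
measurably isomorphic horospherical foliations are homothetic (\cite{Fl}, \cite{W}), so we are done in this case.

Otherwise Lemma 3.3 applies. The formula
$$\sigma(v)=(v,\Phi(v),\Phi|_{W^u(v)})$$
defines almost everywhere a section of the covering $J\longrightarrow SM_1$. It is Borel, since the derivative of
$\Phi$ along leaves is a pointwise limit of Borel maps. So its image is a Borel union of leaves of $J$.
On each component $SM'_1$ of $J$, the normalized lift of $\mu$ is the Bowen--Marcus measure of $M'_1$. By the
uniqueness of this measure, a Borel union of leaves in $SM'_1$ is null or conull. Thus, up to a null set, the image
of $\sigma$ is a union of components of $J$. It has one point in almost every fibre, so it is a single component,
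and this component has degree one over $SM_1$.

It follows that $\Phi=p\circ\Psi$ almost everywhere, where $\Psi : SM_1\longrightarrow SM'_2$ is as in Lemma 3.3 and
$p : SM'_2\longrightarrow SM_2$ is a finite covering. By uniqueness again, $\Psi$ preserves the Bowen--Marcus
measures. So $p$ is injective on a set of full measure, and its degree is one. Hence $\Phi=\Psi$ almost everywhere,
and Lemma 4.1 gives the conjugacy.
\endofproof

\bs
\noindent
{\it Proof of Corollary} 1.4. By Theorem 1.3 the leaves are not homogeneous. Take $M_1=M_2=M$ in Lemma 3.3 and let
$N$ be the degree of $J\longrightarrow SM_1$.
\endofproof

\section{Drift of nearby isometric horospheres}

This section contains the proof of the Main Lemma 3.2.

\subsection{Set-up and choice of constants}

For a leaf $W$ let $I(W)$ be the identity component of its isometry group. The isometry group is a Lie group acting
properly on $W$, and each of its orbit maps in $\ff(W)$ is a closed embedding (see \cite{K}).
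For $\alpha,\beta\in\ff(W)$ set
$$D(\alpha,\beta)=\min\{ d^u(\alpha,\sigma\beta) : \sigma\in I(W)\} .$$
The next lemma describes the orbits by curvature invariants, in the manner of Singer \cite{S}. It is essential that
its constants do not depend on the leaf.

\bs
\noindent
{\bf Lemma 5.1.} {\it There exist a leafwise smooth map $\kappa$ from $\ff$ to a Euclidean space, constant on the
classes of $\approx$, and constants $\rho_0,C_0>0$ such that for every leaf $W$ and all $\alpha,\beta\in\ff(W)$
with $D(\alpha,\beta)\leq\rho_0$ we have}
$$D(\alpha,\beta)\leq C_0\,|\kappa(\alpha)-\kappa(\beta)| .$$

\noindent
{\it Proof.} Consider all components of all the maps $\alpha\mapsto\rr(\alpha g)$, $g\in\G$. Let $r(\alpha)$ be the
dimension of the span of their leafwise differentials at $\alpha$. This function is lower semicontinuous and
$\G$-invariant. By (\ref{eq:min}), applied to the set where it is minimal, it is a constant $r$. By compactness,
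finitely many of these components form a map $\kappa$ of leafwise rank $r$ everywhere.

The connected component through $\alpha$ of a level set of $\kappa$ in $\ff(W)$ is a submanifold tangent to
$\ker d\kappa$. Every map $\rr(\,\cdot\, g)$ is constant on it. By (\ref{eq:cah}) it lies in one orbit of the isometry
group, so it coincides with $I(W)\alpha$.

Let $s=D(\alpha,\beta)<\infty$. Moving $\beta$ in its orbit, we may assume that $d^u(\alpha,\beta)=s$. A minimizing
geodesic from $\beta$ to $\alpha$ then leaves $\beta$ orthogonally to $\ker d\kappa$. Since the rank is constant and
$\ff$ is compact, the non-zero singular values of $d\kappa$ are bounded below by some $c>0$. The leafwise second
derivatives of $\kappa$ are bounded. So $|\kappa(\alpha)-\kappa(\beta)|\geq cs-Cs^2$ with a uniform $C$, and the lemma
follows.
\endofproof

\bs

Choose a connection in $\ff\longrightarrow SM$. Given a frame $\alpha$ over $v$ and a point $w$ near $v$, let
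$\alpha|_w$ be the frame over $w$ obtained by parallel transport along the short geodesic of the auxiliary metric.
{\bf Fix $\delta_0>0$} such that $\alpha|_w$ is defined, depends continuously on $(\alpha,w)$, and satisfies
\begin{equation}\label{eq:delta}
|\kappa(\alpha)-\kappa(\alpha|_w)|\leq \frac{\rho_0}{2C_0}
\end{equation}
whenever $\dist(v,w)\leq\delta_0$. Then {\bf fix $t_0>0$} such that $\dist(v,\phi_tv)\leq\delta_0/2$ for all
$v\in SM$ and $|t|\leq t_0$.

\bs
\noindent
{\bf Lemma 5.2.} {\it Let $\iota : W'\longrightarrow W$ be an isometry between leaves. Let $v_s\in W$ and $w_s\in W'$,
$0\leq s\leq 1$, be paths in these leaves with $\dist(v_s,w_s)\leq\delta_0$, and let $\alpha_s$ be a continuous lift of
$v_s$ to $\ff(W)$. Set $D_s=D(\alpha_s,\iota(\alpha_s|_{w_s}))$. If $D_0\leq\rho_0$, then $D_s\leq\rho_0/2$ for all $s$.}

\bs
\noindent
{\it Proof.} Since $\iota$ preserves $\kappa$, Lemma 5.1 and (\ref{eq:delta}) show that the continuous function $D_s$
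takes no value in $(\rho_0/2,\rho_0]$.
\endofproof

\subsection{Displacement along the flow}

\noindent
{\bf Lemma 5.3.} {\it Let $\alpha$ be a frame over $v$, let $W=W^u(v)$ and $0<|t|\leq t_0$. Assume that there is
$\beta\in\ff(W)$ with $d^u(\alpha,\beta)\leq\rho_0$ and $\beta\approx\alpha|_{\phi_tv}$. Then $W$ is homogeneous.}

\bs
\noindent
{\it Proof.} Let $\iota : \phi_tW\longrightarrow W$ be the isometry taking $\alpha|_{\phi_tv}$ to $\beta$, and consider
the diffeomorphism $f=\iota\circ\phi_t$ of $W$. For $x,y\in W$ let $\bar{d}(x,y)$ be the distance between their
$I(W)$-orbits; this is a pseudo-metric. Apply Lemma 5.2 to any path $v_s$ in $W$ starting at $v$, with
$w_s=\phi_tv_s$. It gives
\begin{equation}\label{eq:small}
\bar{d}(x,f(x))\leq\rho_0 \quad , \quad x\in W .
\end{equation}
The same then holds for $f^{-1}$. By (P2), after replacing $f$ by $f^{-1}$ if necessary, we may assume that $f$ is a
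contraction with ratio $1/\lambda$, where $\lambda=e^{a|t|}>1$. Let $o$ be its fixed point.

Every orbit of $I(W)$ contains a point $x$ with $d^u(o,x)=\bar{d}(o,x)$. Denote this number by $L$, assume that $L\geq 1$,
and set $k=\lceil\log L/\log\lambda\rceil$. Then $d^u(o,f^k(x))\leq 1$, so by (\ref{eq:small}),
$$L\leq 1+\rho_0\,\lceil\log L/\log\lambda\rceil .$$
This bounds $L$. Hence $W/I(W)$ is compact.

By a theorem of Abels \cite{Ab}, if a connected Lie group $I$ acts smoothly and properly on a manifold $W$, and $I_c$
is a maximal compact subgroup, then $W=I\times_{I_c}Z$ for an $I_c$-invariant submanifold $Z$ without boundary.
In particular $W$ is diffeomorphic to the product of $Z$ and a Euclidean space, and $W/I=Z/I_c$. In our case $Z$ is
therefore a closed contractible manifold, that is, a point. So $I(W)$ is transitive.
\endofproof

\subsection{Displacement along stable leaves}

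\noindent
{\bf Lemma 5.4.} {\it Let $x,y\in S\tM$, $y\in W^s(x)$ and $y\neq x$. There is a path $x_s$, $0\leq s\leq 1$, in $W^u(x)$
such that $x_0=x$, $x_s^+\neq y^-$ for all $s$, and $|\Delta(x_1,y)|>t_0$.}

\bs
\noindent
{\it Proof.} Since $y^-\neq x^-$, there is a unique $z\in W^u(x)$ with $z^+=y^-$, and $z\neq x$. Let $u$ run from $x$
towards $z$ along an arc in $W^u(x)$. It is enough to show that $\Delta(u,y)$ is unbounded. The stable horosphere of
$\phi_{\Delta(u,y)}u$ and the unstable horosphere of $y$ are the two opposite horospheres of the vector $[u,y]$.
So the open horoballs they bound are disjoint. If $\Delta(u,y)$ were bounded, then letting $u\to z$ along a
subsequence we would obtain two disjoint open horoballs with the same centre $y^-$. This is impossible.
\endofproof

\bs
\noindent
{\bf Lemma 5.5.} {\it Assume that the leaves are not homogeneous. There exists $\ep_0>0$ such that any frames
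$\alpha\approx\beta$ with $\dist(\alpha,\beta)<\ep_0$ lie over the same leaf and satisfy $d^u(\alpha,\beta)\leq\rho_0$.}

\bs
\noindent
{\it Proof.} Otherwise there are frames $\alpha_i\approx\beta_i$ with $\dist(\alpha_i,\beta_i)\to 0$ for which the
conclusion fails. Lift them to nearby frames over $v_i,v'_i\in S\tM$. By (P4), for large $i$ the leaves $W^u(v_i)$ and
$W^u(v'_i)$ of $S\tM$ are different. Let $\iota_i : W^u(v'_i)\longrightarrow W^u(v_i)$ be the isometry taking $\beta_i$ to
$\alpha_i$. Set
$$w_i=[v_i,v'_i] \quad , \quad t_i=\Delta(v_i,v'_i) \quad , \quad r_i=d^s(v_i,\phi_{-t_i}w_i) .$$
Then $t_i$, $r_i$ and $d^u(w_i,v'_i)$ tend to $0$. Consequently
\begin{equation}\label{eq:start}
d^u(\alpha_i,\iota_i(\alpha_i|_{w_i}))=d^u(\beta_i,\alpha_i|_{w_i})\to 0 .
\end{equation}
If $r_i=0$ for a large $i$, then $w_i=\phi_{t_i}v_i$ with $t_i\neq 0$, and Lemma 5.3 gives a homogeneous leaf.
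So we may assume that $r_i>0$ for all $i$.

By (P2) there are $T_i\to\infty$ with $d^s(\phi_{-T_i}v_i,\phi_{-T_i-t_i}w_i)=1$. Applying deck transformations and
passing to a subsequence, we may assume that
$$\phi_{-T_i}v_i\to x \quad , \quad \phi_{-T_i}w_i\to y .$$
Then $y\in W^s(x)$, and $y\neq x$ by (P4). Take the path $x_s$ from Lemma 5.4. By (P1) it is the uniform limit of paths
$x_{i,s}$ in $W^u(\phi_{-T_i}v_i)$ starting at $\phi_{-T_i}v_i$. For large $i$ the pairs $(x_{i,s},\phi_{-T_i}w_i)$ stay in
a fixed compact subset of the domain of $\Delta$. Define
$$v_{i,s}=\phi_{T_i}x_{i,s}\in W^u(v_i) \quad , \quad w_{i,s}=[v_{i,s},w_i]\in W^u(w_i) .$$
These paths start at $v_i$ and $w_i$. By (\ref{eq:temp}),
$$\sup_s\varrho(v_{i,s},w_i)\to 0 \quad , \quad \Delta(v_{i,0},w_i)=t_i\to 0 \quad , \quad
|\Delta(v_{i,1},w_i)|>t_0 \ \mbox{ for large } i .$$
Let $s_i$ be the first $s$ with $|\Delta(v_{i,s},w_i)|=t_0$. For large $i$ and $s\leq s_i$ we then have
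$\dist(v_{i,s},w_{i,s})\leq\delta_0$. By (\ref{eq:start}), Lemma 5.2 applies on $[0,s_i]$. In view of the definition of $D$,
it gives a frame $\alpha'_i$ over $v_{i,s_i}$ and a frame $\beta'_i$ over the same leaf such that
$$d^u(\alpha'_i,\beta'_i)\leq\rho_0/2 \quad , \quad \beta'_i\approx\alpha'_i|_{w_{i,s_i}} .$$

Now project to $SM$ and pass to a subsequence so that $v_{i,s_i}\to v$, $\alpha'_i\to\alpha$, $\beta'_i\to\beta$ and
$w_{i,s_i}\to\phi_tv$, where $t=\pm t_0$. By (P1), $\beta$ lies over $W^u(v)$ and $d^u(\alpha,\beta)\leq\rho_0/2$.
Since $\approx$ is closed, $\beta\approx\alpha|_{\phi_tv}$. By Lemma 5.3 the leaf $W^u(v)$ is homogeneous, which is a
contradiction.
\endofproof

\subsection{Proof of the Main Lemma}

Take $\ep_0$ from Lemma 5.5. We first show that $I(W)$ is trivial for every leaf $W$.

Cover $\ff$ by $N$ sets of diameter less than $\ep_0$. By Lemma 5.5, each orbit $I(W)\alpha$ is a union of $N$ sets of
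$d^u$-diameter at most $\rho_0$. Being connected, the orbit has $d^u$-diameter at most $N\rho_0$. So $I(W)$ is compact,
and its elements move every point of $W$ by at most $N\rho_0$.

Suppose that $I(W)$ is non-trivial. Then it contains a circle, and hence an isometry $\sigma$ of order two. We exclude
this by the degree argument behind Newman's theorem \cite{N}. For large $T$, the smooth involution
$\sigma'=\phi_{-T}\circ\sigma\circ\phi_T$ of $W'=\phi_{-T}W$ moves every point by less than the injectivity radius of $W'$.
Let $h(x)$ be the midpoint of the minimizing geodesic from $x$ to $\sigma'(x)$. The map $h : W'\longrightarrow W'$ is smooth
and properly homotopic to the identity, so each regular value has an odd number of preimages. On the other hand,
$h\circ\sigma'=h$. The fixed point set of $\sigma'$ has measure zero, and so does its image under $h$. A regular value outside
this image has an even number of preimages. This contradiction shows that $I(W)$ is trivial.

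Thus $D=d^u$. If $\alpha\approx\beta$ and $\dist(\alpha,\beta)<\ep_0$, then Lemmas 5.5 and 5.1 give
$d^u(\alpha,\beta)\leq C_0|\kappa(\alpha)-\kappa(\beta)|=0$.
\endofproof

\section{Horospheres with constant curvature invariants}

We now prove Theorem 1.3. Nothing from Sects. 3--5 is used. By (P3) and continuity, the assumption means that the
operator (\ref{eq:gauss}) and its square have constant traces $k_1$ and $k_2$ on all of $SM$.

\subsection{Dimension three}

If $n=3$, the leaves are complete planes of constant curvature and polynomial volume growth, so they are flat.
This is the case treated in \cite{BCH2}, and we recall the computation. The scalar curvature of $W^u(v)$ at $v$ is
$${\rm Scal}-2\,{\rm Ric}(v,v)+(\tr U)^2-\tr U^2 .$$
With respect to the Liouville measure, $\int{\rm Scal}=3\int{\rm Ric}(v,v)$, and $\int{\rm Ric}(v,v)=-\int\tr U^2$ by
(\ref{eq:ric}). Hence $\int\left((\tr U)^2-2\tr U^2\right)=0$. The integrand is non-positive and vanishes only where $U$ is
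a scalar operator. So $U$, and by (\ref{eq:ric}) also $K$, is scalar everywhere. By Schur's lemma, $M$ has constant
curvature.

{\bf For the rest of this section $m=n-1\geq 3$.}

\subsection{An algebraic set of shape operators}

Fix $v\in SM$ and use a parallel orthonormal frame to identify all the spaces $(\phi_tv)^\perp$ with $\R^m$. Write
$K(t)=K(\phi_tv)$ and $R^\top(t)=R^\top(\phi_tv)$, and let $\Sym$ be the space of symmetric $m\times m$ matrices.
For $A\in\Sym$ let $Y_A$ be the matrix solution of
$$Y''+K(t)Y=0 \quad , \quad Y(0)=I \quad , \quad Y'(0)=A ,$$
and set $j_A(t)=\det Y_A(t)$. The zeros of $j_A$ are the focal times of $A$, and they are isolated. Away from them
define the symmetric operators
$$A(t)=Y_A'(t)\,Y_A(t)^{-1} \quad , \quad G_A(t)=R^\top(t)+\Lambda^2A(t) .$$
Let $V_v$ be {\it the set of all $A\in\Sym$ such that}
\begin{equation}\label{eq:V}
\tr G_A(t)=k_1 \quad \mbox{\it and} \quad \tr G_A(t)^2=k_2 \quad \mbox{\it whenever } j_A(t)\neq 0 .
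\end{equation}
By assumption $U(v)\in V_v$. The following lemma shows that $U(v)$ cannot be a typical point of a subset of $V_v$ of
positive dimension. Tangent vectors to $\Sym$ are regarded as symmetric matrices.

\bs
\noindent
{\bf Lemma 6.1.} {\it Let $\Sigma\subset V_v$ be a $C^1$ submanifold of $\Sym$ of positive dimension containing $U(v)$.}

\ms
(a) {\it No tangent vector to $\Sigma$ at $U(v)$ is invertible.}

\ms
(b) {\it There are points arbitrarily close to $U(v)$ at which $\Sigma$ has an invertible tangent vector.}

\bs
\noindent
{\it Proof.} Write $U=U(v)$. For $A=U+Q\in\Sym$, reduction of order gives
$$Y_A(t)=Y_U(t)\,(I+N(t)Q) \quad , \quad N(t)=\int_0^t\left(Y_U(s)^TY_U(s)\right)^{-1}ds .$$
For $t<0$ set $B(t)=-N(t)^{-1}$, so that $I+N(t)Q=-N(t)(B(t)-Q)$. By (P2), as $t$ goes from $0$ to $-\infty$ the
positive definite matrix $B(t)$ decreases strictly from $+\infty$ to $0$. Following the eigenvalues of $B(t)-Q$, we get
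\begin{equation}\label{eq:index}
\sum_{t<0}\dim\ker Y_A(t)=\mbox{the number of positive eigenvalues of } Q .
\end{equation}

Now let $A\in V_v$. Differentiating $j'_A=j_A\tr A(t)$ and using the first equation in (\ref{eq:V}), we obtain
$$j''_A=\left(2\tr\Lambda^2A(t)-\tr K(t)\right)j_A=\left(2k_1-2\tr R^\top(t)-\tr K(t)\right)j_A .$$
By continuity, $j_A$ satisfies this linear equation for all $t$. Its coefficient does not depend on $A$, and $j_U$ is a
positive solution. So $(j_A/j_U)'$ is a constant multiple of $1/j_U^2$. It follows that $j_A$ has at most one zero, and
that this zero is simple. By (\ref{eq:index}),
\begin{equation}\label{eq:one}
\mbox{\it for $A\in V_v$ the matrix $A-U$ has at most one positive eigenvalue.}
\end{equation}

(a) Let $A_s=U+s\dot{A}+o(s)$ be a curve in $\Sigma$. Applying (\ref{eq:one}) for small $s$ of both signs, we see that
$\dot{A}$ has at most one positive and at most one negative eigenvalue. So its rank is at most $2<m$.

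\ms

(b) If $0<A\leq U$ and $A\neq U$, then $\tr\Lambda^2A<\tr\Lambda^2U$, so $A\notin V_v$. Hence for every
$A\in V_v\setminus\{U\}$ close to $U$, the matrix $A-U$ has exactly one positive eigenvalue. Thus $j_A$ has exactly one zero
$\tau(A)$, which is negative and simple. The formula for $Y_A$ shows that $\tau(A)\to-\infty$ as $A\to U$.

Give $\R^m\times\R^m$ the symplectic form $\Omega((q,p),(q',p'))=\langle q,p'\rangle-\langle p,q'\rangle$, and consider
the Lagrangian subspaces
$$L_A(t)=\{(Y_A(t)q,Y'_A(t)q) : q\in\R^m\} .$$
For $t\neq\tau(A)$ this is the graph of $A(t)$. As $t\to\tau(A)$ we have $|\tr A(t)|=|j'_A/j_A|\to\infty$, so the largest
absolute value of an eigenvalue of $A(t)$ tends to infinity. By the second equation in (\ref{eq:V}), $\Lambda^2A(t)$ stays
bounded; that is, the products of pairs of eigenvalues stay bounded. So the other $m-1$ eigenvalues tend to zero. Therefore
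\begin{equation}\label{eq:tube}
L_A(\tau(A))=e^\perp\times\R e \quad \mbox{for some unit vector } e\in\R^m .
\end{equation}

Recall that the velocity of a $C^1$ curve $L_s$ of Lagrangian subspaces is identified with the quadratic form
$z_s\mapsto\Omega(z_s,\dot{z}_s)$ on $L_s$, where $z_s\in L_s$ is any $C^1$ curve. This identification is linear and is
preserved by linear symplectic maps. For the graphs of symmetric matrices $A_s$ the form is $\langle q,\dot{A}_sq\rangle$.

Take a $C^1$ arc $A_s$, $s\geq 0$, in $\Sigma$ with $A_0=U$ and $A_s\neq U$ for $s>0$. For small $s>0$ the function
$\tau(s)=\tau(A_s)$ is $C^1$ by the implicit function theorem, and it tends to $-\infty$ as $s\to 0$. So there are
arbitrarily small $s$ with $\tau'(s)\neq 0$. Fix one of them, and set $L(s,t)=L_{A_s}(t)$. At $t=\tau(s)$ we have
$$\partial_sL=\frac{d}{ds}L(s,\tau(s))-\tau'(s)\,\partial_tL .$$
By the Jacobi equation, $\partial_tL$ is the form $-\langle q,Kq\rangle-|p|^2$. By (\ref{eq:tube}), the form
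$\frac{d}{ds}L(s,\tau(s))$ vanishes on $e^\perp\times\{0\}$ and on $\{0\}\times\R e$, because there one can take curves $z_s$
with $p\equiv 0$ and $q\equiv 0$, respectively. So on these two complementary subspaces $\partial_sL$ is equal to
$$\tau'(s)\,\langle q,Kq\rangle \quad \mbox{and} \quad \tau'(s)\,|p|^2 ,$$
respectively. As $K$ is negative definite, these are definite forms of opposite signs, and $\partial_sL$ is
non-degenerate. For fixed $t$, the subspace $L(s,t)$ is the image of the graph of $A_s$ under a symplectic map independent
of $s$. Hence $\dot{A}_s$ is invertible.
\endofproof

\subsection{Smoothness on an open set}

We use the following properties of semi-algebraic sets (see \cite{BCR}, \cite{DM}). Sets defined from semi-algebraic ones
by first order formulas are semi-algebraic. If such a set has dimension at most $k$, its points near which it is not a
$k$-dimensional $C^1$ submanifold form a set of dimension less than $k$, and this set depends semi-algebraically on
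parameters. A nowhere dense semi-algebraic subset of a semi-algebraic $k$-manifold has dimension less than $k$. Finally,
a semi-algebraic family of finite sets is a finite union of graphs of $C^\infty$ maps defined on $C^\infty$ submanifolds of
the parameter space.

\bs
\noindent
{\bf Lemma 6.2.} {\it The operator field $U$ is $C^\infty$ on a non-empty open subset of $SM$.}

\bs
\noindent
{\it Proof.} Choose a smooth orthonormal frame of $v^\perp$ over a non-empty open set $O\subset SM$.
The matrices $Y_A(t)$ and $Y'_A(t)$ are affine in $A$. So for each $t$ the expressions
$$j_A(t)^5\left(\tr G_A(t)^i-k_i\right) \quad , \quad i=1,2 ,$$
are polynomials in $A$ of bounded degree. They vanish where $j_A(t)=0$, and their coefficients are smooth functions of
$v\in O$. The set $V_v$ is the common zero set of these polynomials for all rational $t$. By Hilbert's basis theorem,
finitely many rational times suffice for each $v$. By Baire's theorem, the same finite set of times works for all $v$ in
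some non-meagre set $E\subset O$.

Let $c : O\longrightarrow\R^l$ be the smooth map listing the coefficients of these finitely many polynomials.
For $X\subset\R^l\times\Sym$ write $X_\xi$ for its fibre over $\xi\in\R^l$. We have shown that there is a semi-algebraic $X$
with
\begin{equation}\label{eq:X}
U(v)\in X_{c(v)}\subset V_v \quad , \quad v\in E .
\end{equation}
Among all such $X$ choose one for which $k=\max_\xi\dim X_\xi$ is least.

Suppose that $k>0$. Let $X^\circ$ be the set of $(\xi,A)\in X$ such that $X_\xi$ is a $k$-dimensional $C^1$ submanifold near
$A$ and one of the following holds: (i) some tangent vector to $X_\xi$ at $A$ is invertible; (ii) $X_\xi$ has no invertible
tangent vector at any point near $A$. The set $X^\circ$ is semi-algebraic. A point of a fibre of $X\setminus X^\circ$ either
lies outside the $k$-dimensional regular part of $X_\xi$, or lies on the boundary of the open subset of that part defined
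by (i). So the fibres of $X\setminus X^\circ$ have dimension less than $k$. By Lemma 6.1, $(c(v),U(v))\notin X^\circ$ for all
$v\in E$. Thus $X\setminus X^\circ$ satisfies (\ref{eq:X}), contrary to the choice of $X$.

Hence $k=0$, and $X$ is a finite union of graphs. For one of them, say that of $F : C\longrightarrow\Sym$, the set
$$E'=\{v\in E : c(v)\in C ,\ U(v)=F(c(v))\}$$
is non-meagre. So $E'$ is dense in a neighbourhood of some point $v_0\in E'$. Extend $F$ smoothly to a neighbourhood of
$c(v_0)$ in $\R^l$. By continuity, $U=F\circ c$ near $v_0$.
\endofproof

\subsection{Smoothness everywhere}

The last step is a regularity bootstrap of a familiar kind.

\bs
\noindent
{\bf Lemma 6.3.} {\it If $U$ is $C^\infty$ on a non-empty open set $O\subset SM$, then it is $C^\infty$ on $SM$.}

\bs
\noindent
{\it Proof.} Set $P=(U+S)^{-1}$. By (\ref{eq:ric}) this field satisfies the linear equation
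$$P'=I-SP-PS .$$
Integrating it, we get $P(v)={\mathcal L}(v)P(\phi_1v)+{\mathcal Q}(v)$, where ${\mathcal L}(v)$ is a linear map, and where
${\mathcal L}$ and ${\mathcal Q}$ have bounded derivatives of all orders along stable leaves.

By (P3) there is $v_0\in O$ such that the sequence $v_j=\phi_{-j}v_0$, $j\geq 0$, is dense in $SM$. Parametrize the closed
stable disc of radius $r$ about $v_j$ by the exponential map of its leaf, and trivialize $v^\perp$ over it by radial parallel
transport in the leaf. Take $r$ so small that the disc about $v_0$ lies in $O$, and that in these charts $\phi_1$ is given by
maps $f_j$, fixing the origin, with $\|Df_j\|\leq\theta$ for a fixed $\theta<1$. Let $p_j$ be the expression of $P$ in the chart
at $v_j$. Then $p_0$ is $C^\infty$, the $p_j$ are uniformly bounded, and
$$p_{j+1}={\mathcal L}_j\cdot(p_j\circ f_j)+{\mathcal Q}_j ,$$
where ${\mathcal L}_j$, ${\mathcal Q}_j$ and $f_j$ are bounded in each $C^k$ norm uniformly in $j$. Consequently
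$$\|D^kp_{j+1}\|_0\leq C\theta^k\,\|D^kp_j\|_0+C_k\,(\|p_j\|_{C^{k-1}}+1) ,$$
with $C$ independent of $k$. On a ball we have $\|p\|_{C^{k-1}}\leq\ep\|D^kp\|_0+C_{k,\ep}\|p\|_0$ for every $\ep>0$.
So for every $k$ with $C\theta^k\leq 1/4$,
$$\|D^kp_{j+1}\|_0\leq\frac{1}{2}\,\|D^kp_j\|_0+C'_k .$$
Thus the sequence $p_j$ is bounded in every $C^k$ norm.

Since the $v_j$ are dense and $P$ is continuous, (P1) and the Arzel\`a--Ascoli theorem show that $P$ is uniformly $C^\infty$
along all stable leaves. The same is then true for $U=P^{-1}-S$. It is also uniformly $C^\infty$ along weak unstable leaves.
By Journ\'e's lemma \cite{J}, a function which is uniformly $C^\infty$ along two transverse foliations with uniformly
$C^\infty$ leaves is $C^\infty$.
\endofproof

\bs
\noindent
{\it Proof of Theorem} 1.3. The case $n=3$ was done in Sect. 6.1. For $n\geq 4$, Lemmas 6.2 and 6.3 show that $U$ is
$C^\infty$. So the unstable distribution of the geodesic flow is $C^\infty$, and by the symmetry $v\mapsto -v$ so is the stable
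one. By \cite{BFL}, the geodesic flow of $M$ is then smoothly conjugate to that of a closed locally symmetric manifold of
negative curvature. By \cite{BCG}, $M$ is isometric to that manifold.
\endofproof

\end{document}
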